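\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{facts}[thm]{Known Facts}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\tr}{\operatorname{tr}}

\title{Non-Haken Dehn fillings at distance at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that two given closed non-Haken $3$-manifolds occur as Dehn fillings at distance at least three on only finitely many hyperbolic knot manifolds, and we bound the volumes of these knot manifolds explicitly. Consequently a non-Haken manifold is obtained by $p/q$-surgery with $|q|\ge3$ on only finitely many nontrivial knots in $S^3$. The corresponding statement for integer surgeries is false. The main tool is an upper bound for the Mahler measure of the canonical factor of the $A$-polynomial which is linear in the area of its Newton polygon.
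\end{abstract}

\section{Introduction}

A \emph{hyperbolic knot manifold} is a compact orientable $3$-manifold $M$ with torus boundary whose interior has a complete hyperbolic metric of finite volume. We write $M(\alpha)$ for the Dehn filling of $M$ along a slope $\alpha$, and $\Delta(\alpha,\beta)$ for the distance between two slopes. For a knot $K\subset S^3$, the result of $p/q$-surgery is denoted $S^3_K(p/q)$; this slope has distance $|q|$ from the meridian. A closed connected orientable $3$-manifold $Y$ is \emph{non-Haken} if it is irreducible and contains no orientable incompressible surface of positive genus. By the Geometrization Theorem such a $Y$ is hyperbolic or Seifert fibred, and in the second case we put $\vol(Y)=0$. Spherical space forms are non-Haken. So are all but finitely many fillings of any $M$ which contains no closed essential surface \cite{Ha}.

For fillings with finite fundamental group we recall the following.

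\begin{facts}\label{known1}
Let $M$ be a hyperbolic knot manifold.
\newline
(1) Two slopes on $\partial M$ giving cyclic fundamental groups have distance at most one \cite{CGLS}. Two slopes giving finite fundamental groups have distance at most three \cite{BZ3}.
\newline
(2) If $M$ is the exterior of a knot in $S^3$, two slopes giving finite fundamental groups have distance at most two \cite{NZ}.
\end{facts}

Ni and Zhang \cite{NZ} also prove that certain prism manifolds arise from only one knot in $S^3$, up to mirror image. Following Gu, they conjecture a finite list of hyperbolic knots accounting for all tetrahedral, octahedral and icosahedral surgeries. Behind these statements lies the question of how many knots can have a surgery yielding a prescribed manifold; compare \cite[Problem 3.6(D)]{Ki}. What is known for general manifolds depends on the distance.

\begin{facts}\label{known2}
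(1) For every integer $p$ there are infinitely many knots in $S^3$ with the same $p$-surgery \cite{Os,AJLO}. There are infinitely many hyperbolic knots whose $4$-surgeries are the same non-Haken Seifert fibred space \cite{Te}.
\newline
(2) For a closed manifold $Y$ and $\varepsilon>0$, only finitely many hyperbolic knot manifolds have a slope of length more than $2\pi+\varepsilon$ yielding $Y$. Hence only finitely many hyperbolic knots in $S^3$ have a $p/q$-surgery yielding $Y$ with $|q|>22$ \cite{CLa}.
\newline
(3) With the cusp area bound of \cite{CM}, it follows from (2) that only finitely many hyperbolic knot manifolds have two prescribed fillings at distance at least $12$.
\end{facts}

At small distance both slopes may be short, and the negatively curved metrics used in \cite{CLa} are not available. In this paper we prove finiteness down to distance three for non-Haken fillings, with no assumption on lengths. The statement involves an integer $n(Y)\ge0$, defined in Section~\ref{sect:partI}, which counts the characters of $Y$ with multiplicity. It is zero for lens spaces. For an integral homology sphere with reduced character scheme it is the number of irreducible $SL_2(\C)$-characters.

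\begin{thm}\label{main}
Consider triples $(M,\alpha,\beta)$, where $M$ is a hyperbolic knot manifold, $M(\alpha)$ and $M(\beta)$ are non-Haken, and $\Delta=\Delta(\alpha,\beta)\ge3$.
\newline
(1) For any $Y_1$ and $Y_2$ there are, up to homeomorphism, only finitely many such triples with $M(\alpha)\cong Y_1$ and $M(\beta)\cong Y_2$.
\newline
(2) If $n(M(\alpha))\le N$ and $n(M(\beta))\le N$, then
\[
\vol(M)\le\max\{\vol(M(\alpha)),\vol(M(\beta))\}+\frac{56\,N^2}{(\sqrt\Delta-\sqrt2)^2}.
\]
(3) For each $N$ there are only finitely many such triples in which both fillings are Seifert fibred and have $n\le N$.
\end{thm}

For knots in $S^3$ the hyperbolicity assumption can be dropped.

\begin{cor}\label{knots}
Let $Y$ be non-Haken. There are only finitely many pairs $(K,p/q)$, with $K$ a nontrivial knot in $S^3$ and $|q|\ge3$, such that $S^3_K(p/q)\cong Y$.
\end{cor}

By Known Facts~\ref{known2}~(1), both Theorem~\ref{main}~(1) and Corollary~\ref{knots} fail at distance one.

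The proof rests on a result which holds for all hyperbolic knot manifolds. Let $R_0$ be the component of the $SL_2(\C)$-representation variety of $M$ containing a lift of the holonomy. Let $A$ be the factor of the $A$-polynomial defined by $R_0$ and its Galois conjugates, let $P$ be its Newton polygon, and let $m(A)$ be its logarithmic Mahler measure.

\begin{thm}\label{polygon}
Let $M$ be a hyperbolic knot manifold.
\newline
(1) $m(A)\le\frac{\pi}{\sqrt8}\Area(P)$.
\newline
(2) The volumes of any two representations in $R_0$ differ by at most $\sqrt2\,\pi^2\Area(P)$.
\newline
(3) If $R_0$ is invariant under complex conjugation, then $\vol(M)\le\frac{\pi^2}{\sqrt2}\Area(P)$. Only finitely many such $M$ have $\Area(P)$ below a given bound.
\end{thm}

Several ingredients come from earlier work. Estimating the Culler--Shalen norm of a slope by the characters of the filled manifold is the method of \cite{CGLS,BZ1,BZ2}; see also \cite{Cu}. Boyer and Zhang \cite{BZ3} used the resulting restrictions on $P$ to rule out possible $A$-polynomials. The relation between Mahler measure and volume goes back to Boyd \cite{Bo}. Guilloux and March\'e \cite{GM} studied it for exact polynomials in general, together with their amoebas and their rigidity, and Lemma~\ref{osc} below is their inequality. To our knowledge the upper bound in Theorem~\ref{polygon}~(1) and the finiteness statements are new.

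Our argument gives nothing at distance one or two, where the finite surgeries on hyperbolic knots in $S^3$ occur. In particular it does not settle the conjectures of \cite{NZ}. It also does not apply to Haken fillings. We expect the following, but do not prove it.

\begin{conj}
Theorem~\ref{main}~(1) and Corollary~\ref{knots} also hold at distance two.
\end{conj}

Section~\ref{sect:CS} collects what we need on the Culler--Shalen norm, the $A$-polynomial and volumes of representations. Theorem~\ref{polygon} is proved in Section~\ref{sect:polygon}, using the area of the amoeba of $A$. The proof of Theorem~\ref{main} has two parts. In Section~\ref{sect:partI} we bound the norm of a non-Haken slope. In Section~\ref{sect:partII} we deduce that there are finitely many possibilities for $A$, hence for $\vol(M)$, hence for $M$. Corollary~\ref{knots} is proved there as well.

\section{$SL_2(\C)$-character variety, Culler--Shalen norm, and volume}\label{sect:CS}

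Let $M$ be a hyperbolic knot manifold. We identify $H=H_1(\partial M;\Z)$ with a subgroup of $\pi_1(M)$, and use the same letter for a slope and for a primitive class representing it. Areas in $H\otimes\R$ and in its dual are normalized so that a basis of the lattice spans area one.

Let $\rho_0\colon\pi_1(M)\to SL_2(\C)$ be a lift of the holonomy, $R_0$ the component of the representation variety containing it, and $X_0$ the set of characters of $R_0$. Then $X_0$ is an irreducible curve, and the function $f_\gamma(\chi)=\chi(\gamma)^2-4$ is non-constant on it for every nonzero $\gamma\in H$ \cite[Proposition 1.1.1]{CGLS}. Let $X_0,\dots,X_k$ be the images of $X_0$ under $\mathrm{Aut}(\C)$, with corresponding components $R_0,\dots,R_k$. Let $\Gamma$ be the disjoint union of the smooth projective models of the $X_i$. A point of $\Gamma$ is \emph{ideal} if it does not lie over a character. We write $Z_z(f)\ge0$ for the order of zero of a function $f$ at $z\in\Gamma$, and put
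\[
\|\gamma\|=\sum_{z\in\Gamma}Z_z(f_\gamma),\qquad s=\sum_{z\in\Gamma}\ \min_{0\ne\gamma\in H}Z_z(f_\gamma).
\]
Thus
\begin{equation}\label{eq:min}
\|\gamma\|\ge s\quad\text{for all nonzero }\gamma\in H.
\end{equation}

\begin{thm}[\cite{CGLS}]\label{cgls}
(1) The function $\|\cdot\|$ extends to a norm on $H\otimes\R$.
\newline
(2) Let $z\in\Gamma$ lie over $\chi\in X_i$, and suppose $Z_z(f_\gamma)>Z_z(f_{\gamma'})$ for nonzero $\gamma,\gamma'\in H$. Then $\chi$ is the character of some $\rho\in R_i$ with $\rho(\gamma)=\pm I$ whose image in $PSL_2(\C)$ is not cyclic.
\newline
(3) Suppose that the same inequality holds at an ideal point, and that $\gamma$ is a slope which is not a boundary slope. Then $M$ contains a closed surface which is incompressible in $M(\gamma)$.
\newline
(4) Suppose that $b_1(M)=1$ and $\gamma$ is a boundary slope. Then one of the following holds: $M(\gamma)$ is Haken; $M(\gamma)$ is a connected sum of two nontrivial lens spaces; $M$ fibres over the circle with planar fibre of slope $\gamma$; or $M$ contains a closed surface which is incompressible in $M(\gamma')$ whenever $\Delta(\gamma,\gamma')>1$.
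\end{thm}

These are Section 1.4, Propositions 1.5.2 and 1.6.1, and Theorem 2.0.3 of \cite{CGLS}. Parts (1)--(3) are stated there for $X_0$, and they pass to each $X_i$ by applying an automorphism of $\C$.

We next recall the $A$-polynomial \cite{CCGLS}. Consider the curve of pairs $(\chi,\xi)$, where $\chi\in\bigcup X_i$ and $\xi\in\mathrm{Hom}(H,\C^*)$ satisfy $\chi(\gamma)=\xi(\gamma)+\xi(\gamma)^{-1}$ for all $\gamma\in H$. Its smooth projective model $\widehat\Gamma$ is a branched double cover of $\Gamma$. The eigenvalue $\xi_\gamma=\xi(\gamma)$ is a function of degree $\|\gamma\|/2$ on $\widehat\Gamma$. Let $C$ be the closure of the image of this curve in $\mathrm{Hom}(H,\C^*)$, and $\widehat C$ the smooth projective model of $C$.

The curve $C$ is invariant under $\mathrm{Aut}(\C)$ and under $\xi\mapsto\xi^{-1}$. So it is the zero set of a Laurent polynomial $A=\sum_{\nu\in H}a_\nu\xi_\nu$ with coprime integer coefficients and no repeated factor, and the Newton polygon $P\subset H\otimes\R$ of $A$ has a centre of symmetry. For a slope $\gamma$, let $w(\gamma)$ be the length of the interval $\{\gamma\cdot\nu:\nu\in P\}$, where the dot is the intersection pairing. It is the degree of $\xi_\gamma$ on $\widehat C$, so
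\begin{equation}\label{eq:width}
0<w(\gamma)\le\|\gamma\|/2.
\end{equation}
In particular $P$ has nonempty interior.

\begin{lem}[Cooper--Long \cite{CLo}]\label{corners}
If $\nu$ is a vertex of $P$, then $a_\nu=\pm1$.
\end{lem}

\begin{proof}[{\bf Proof}]
We recall the argument. Suppose that a prime $p$ divides $a_\nu$, and let $v$ be a $p$-adic valuation on $\overline{\mathbb Q}$. Consider the set of $u\in\mathrm{Hom}(H,\R)$ for which $v(a_\mu)+u(\mu)$ is least at $\mu=\nu$. It is a convex polygonal region with nonempty interior, and it does not contain $0$. So one of its sides does not lie on a line through $0$. Each rational point $u$ on this side equals $v\circ\xi$ for infinitely many algebraic points $\xi\in C$, and all but finitely many of these come from representations over number fields. The action on the Bruhat--Tits tree then shows that the kernel of $u$ is a boundary slope. This gives infinitely many boundary slopes, contradicting \cite{Ha}.
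\end{proof}

The volume $\Vol(\rho)$ of a representation of $\pi_1(M)$ in $SL_2(\C)$ or $PSL_2(\C)$ may be defined as follows. Triangulate $M$ and cone its boundary to a point. Send the lifts of the vertices of $M$ equivariantly into $\mathbb H^3$, and the lifts of the cone point equivariantly to fixed points at infinity of the peripheral subgroups. Then add up the signed volumes of the straightened simplices. The result is independent of all choices \cite{Du,Fr}. The same definition without the cone applies to closed manifolds.

For a basis of $H$ with eigenvalue functions $x,y$, put
\[
\eta=\log|x|\,d\arg y-\log|y|\,d\arg x .
\]
Up to sign this form does not depend on the basis.

\begin{thm}\label{volume}
(1) $\Vol$ is continuous and invariant under conjugation. Moreover $|\Vol(\rho_0)|=\vol(M)$ and $\Vol(\bar\rho)=-\Vol(\rho)$.
\newline
(2) Along a smooth path of representations whose peripheral images are diagonalizable and not central, $d\Vol=\pm2\eta$, with a fixed sign.
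\newline
(3) If $\rho(\gamma)=\pm I$ for a slope $\gamma$, then $\Vol(\rho)$ is the volume of the induced $PSL_2(\C)$-representation of $\pi_1(M(\gamma))$.
\newline
(4) If $Y$ is non-Haken, the volumes of the $PSL_2(\C)$-representations of $\pi_1(Y)$ form a finite subset of $[-\vol(Y),\vol(Y)]$.
\end{thm}

Part (2) is Hodgson's form of the Schl\"afli formula; see \cite[Section 4.5]{CCGLS} and \cite[Section 2]{Du}. The other parts are standard, and we indicate the reasons. Continuity holds because a limit of fixed points is a fixed point and each simplex has at most one ideal vertex. For (3), place all vertices of the filling solid torus on a geodesic or a plane which is invariant under its core and has the chosen fixed point at infinity. The simplices of the solid torus and of the cone are then flat. For (4), the bound is Gromov's inequality. Finiteness holds because $Y$ has finitely many $PSL_2(\C)$-characters \cite{CS,BZ2} and reducible representations have volume zero.

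\begin{lem}\label{primitive}
The form $\eta$ has a primitive $V$ which is continuous on all of $\widehat C$. Moreover there are a component $\widehat C_0$ of $\widehat C$, a constant $\kappa$ and a sign with the following property. For every $\rho\in R_0$ there is $z\in\widehat C_0$ such that
\[
\Vol(\rho)=\kappa\pm2V(z),\qquad \xi_\gamma(z)+\xi_\gamma(z)^{-1}=\tr\rho(\gamma)\quad(\gamma\in H).
\]
\end{lem}

\begin{proof}[{\bf Proof}]
All but finitely many characters in $\bigcup X_i$ are irreducible. So $\Vol$ defines a function on $\widehat\Gamma$ minus a finite set, and by Theorem~\ref{volume}~(2) the form $\eta$ is exact there. A multiple of any loop in $\widehat C$ avoiding a suitable finite set lifts to $\widehat\Gamma$. Hence $\eta$ is exact on $\widehat C$ minus a finite set.

Near one of the omitted points, in a local coordinate $t$, the form $\eta$ is a constant multiple of $d\arg t$ plus a form with coefficients of size $O(\log(1/|t|))$. Exactness forces the constant to vanish, so the primitive extends continuously.

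Choose a component of $\widehat\Gamma$ over $X_0$, and let $\widehat C_0$ be its image. On this component $\Vol\mp2V$ is constant. This proves the last assertion for generic $\rho\in R_0$. The general case follows by taking limits, since $\Vol$ is continuous and $\widehat C_0$ is compact.
\end{proof}

\section{Proof of Theorem~\ref{polygon}}\label{sect:polygon}

Choose a basis of $H$ so that no side of $P$ is parallel to the first basis vector, and let $x,y$ be the eigenvalue functions of this basis. By Lemma~\ref{corners}, after multiplying $A$ by a monomial and a sign we have
\[
A=y^d+c_{d-1}(x)y^{d-1}+\dots+c_0(x),\qquad c_j\in\Z[x^{\pm1}],
\]
where $c_0$ is a monomial. For $x\in\C^*$ let $y_1(x),\dots,y_d(x)\in\C^*$ be the roots.

The \emph{amoeba} $\mathcal A\subset\R^2$ is the image of $C$ under $(x,y)\mapsto(\log|x|,\log|y|)$. The \emph{Ronkin function} $F(u)$ is the mean of $\log|A|$ over the torus $|x|=e^{u_1}$, $|y|=e^{u_2}$. It is convex, and $F(0)=m(A)$. Jensen's formula gives
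\begin{equation}\label{eq:jensen}
F(u)=\frac1{2\pi}\int_0^{2\pi}\sum_{j=1}^d\max\bigl\{u_2,\log|y_j(e^{u_1+i\theta})|\bigr\}\,d\theta .
\end{equation}
Let $h(u)=\max_{\nu\in P}\langle\nu,u\rangle$ be the support function of $P$. The triangle inequality shows that $F-h$ is bounded above.

\begin{lem}\label{off}
If $u\notin\mathcal A$, then $F(u)\le h(u)$.
\end{lem}

\begin{proof}[{\bf Proof}]
No point of $C$ has $|x|=e^{u_1}$ and $|y|=e^{u_2}$. So the points of $\widehat C$ with $|x|=e^{u_1}$ and $|y|>e^{u_2}$ form a closed $1$-cycle $\sigma$, oriented by $\arg x$. The number $\nu_2$ of roots with $|y_j|<e^{u_2}$ is constant along the circle $|x|=e^{u_1}$. By \eqref{eq:jensen},
\[
F(u)=\nu_2u_2+\frac1{2\pi}\int_\sigma\log|y|\,d\arg x
=\nu_2u_2+\frac{u_1}{2\pi}\int_\sigma d\arg y-\frac1{2\pi}\int_\sigma\eta .
\]
The last integral vanishes by Lemma~\ref{primitive}. Thus $F(u)=\langle\nu,u\rangle$, where $\nu_1=\frac1{2\pi}\int_\sigma d\arg y$.

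The integer vector $\nu$ is locally constant in $u$, so $F=\langle\nu,\cdot\rangle$ on an open set. By convexity $F\ge\langle\nu,\cdot\rangle$ everywhere. Therefore $\langle\nu,\cdot\rangle-h$ is bounded above. Being positively homogeneous, it is nowhere positive.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{polygon} (1)}]
Let $c$ be the centre of $P$, and put $F_0=F-\langle c,\cdot\rangle$ and $h_0=h-\langle c,\cdot\rangle$. Since $C$ is invariant under inversion, the convex function $F_0$ is even. So $F_0\ge F_0(0)=m(A)$ everywhere, and $m(A)\ge0$ by \eqref{eq:jensen}. Lemma~\ref{off} now shows that
\[
\{u:h_0(u)<m(A)\}\subset\mathcal A .
\]
The set on the left has area $m(A)^2\Area(P^\circ)$, where $P^\circ$ is the polar polygon of $P-c$. Passare and Rullg\aa rd \cite{PR} proved that the amoeba of any Laurent polynomial in two variables has area at most $\pi^2$ times that of its Newton polygon. Mahler \cite{Ma1} proved that $\Area(P)\Area(P^\circ)\ge8$ for every centrally symmetric convex polygon. Hence
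\[
m(A)^2\le\frac{\pi^2\Area(P)}{\Area(P^\circ)}\le\frac{\pi^2}{8}\Area(P)^2 .\qedhere
\]
\end{proof}

The next inequality is due to Guilloux and March\'e \cite{GM}. We give a proof which allows $C$ to be singular and reducible.

\begin{lem}\label{osc}
On each component of $\widehat C$ we have $\max V-\min V\le2\pi\,m(A)$.
\end{lem}

\begin{proof}[{\bf Proof}]
Write $u=(\log|x|,\log|y|)$. By Sard's theorem, for almost every $t$ between $\min V$ and $\max V$ the level set $\{V=t\}$ in the given component is a nonempty union of smooth circles, on which $x,y\in\C^*$ and $\eta\ne0$. Let $v$ be a nonzero tangent vector to such a circle. Then $\eta(v)=0$, so $\eta(iv)\ne0$. By the Cauchy--Riemann equations,
\[
\eta(iv)=(u_1\,du_2-u_2\,du_1)(v).
\]
Hence $u\ne0$ on the circle, and the polar angle of $u$ is strictly monotone along it. So $u$ winds around the origin, and the circle meets
\[
\sigma_0=\{|x|=1,\ |y|>1\}\subset\widehat C .
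\]
Thus $V(\sigma_0)$ contains almost all of $[\min V,\max V]$. The set $\sigma_0$ is a finite union of arcs, and its image has measure at most
\[
\int_{\sigma_0}|\eta|=\int_{\sigma_0}\log|y|\,|d\arg x|=2\pi F(0),
\]
by \eqref{eq:jensen}.
\end{proof}

Part (2) of Theorem~\ref{polygon} follows. By Lemmas~\ref{primitive} and~\ref{osc}, two volumes differ by at most $4\pi\,m(A)$, which by part (1) is at most $\sqrt2\,\pi^2\Area(P)$.

\begin{lem}\label{finite}
For each $c>0$ there is a finite set $D(c)\subset\R$ with the following property. Suppose that $M$ is a hyperbolic knot manifold with $\Area(P)\le c$, and that $\gamma$ is a slope with $w(\gamma)\le c$. If $\rho,\rho'\in R_0$ and $\tr\rho(\gamma),\tr\rho'(\gamma)\in\{\pm2\}$, then $\Vol(\rho)-\Vol(\rho')\in D(c)$.
\end{lem}

\begin{proof}[{\bf Proof}]
The lattice polygon $P$ contains a lattice triangle of area $1/2$. After a translation and a change of basis, we may take its vertices to be $(0,0)$, $(1,0)$ and $(0,1)$. The bound on $\Area(P)$ then bounds the coordinates of every vertex of $P$, and the bound on $w(\gamma)$ bounds the coordinates of $\gamma$.

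A polynomial of degrees $d_1,d_2$ in its two variables has coefficients of absolute value at most $2^{d_1+d_2}e^{m(A)}$ \cite{Ma2}. By Theorem~\ref{polygon}~(1), the integer coefficients of $A$ are therefore bounded in terms of $c$. So there are finitely many possibilities for the pair $(A,\gamma)$.

For each of them, $\xi_\gamma$ is non-constant on every component of $\widehat C$, so only finitely many points of $\widehat C$ have $\xi_\gamma=\pm1$. By Lemma~\ref{primitive}, $\Vol(\rho)-\Vol(\rho')$ is $\pm2$ times the integral of $\eta$ between two of these points on the same component. These integrals depend only on $A$ and $\gamma$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{polygon} (3)}]
Both $\rho_0$ and $\bar\rho_0$ lie in $R_0$, and their volumes differ by $2\vol(M)$. So the inequality follows from part (2).

Both representations have trace $\pm2$ on every slope. As in the proof of Lemma~\ref{finite}, a bound on $\Area(P)$ bounds the widths of a suitable basis of $H$. That lemma then leaves finitely many possibilities for $\vol(M)$. By the J\o rgensen--Thurston theorem \cite[Chapters 5 and 6]{Th}, only finitely many hyperbolic $3$-manifolds have a given volume.
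\end{proof}

\section{Proof of Theorem~\ref{main}--Part (I)}\label{sect:partI}

We first define $n(Y)$. Let $Y$ be non-Haken, and let
\[
1\to\{\pm1\}\to G\to\pi_1(Y)\to1
\]
be a central extension. There are finitely many of these, since $\pi_1(Y)$ is finitely presented. Consider the affine scheme of representations $G\to SL_2(\C)$ which send the central element $-1$ to $-I$. Let $\mathcal X(G)$ be the spectrum of the conjugation-invariant part of its coordinate ring, with nilpotent elements retained. For the split extension this is the usual character scheme of $\pi_1(Y)$.

The scheme $\mathcal X(G)$ is finite. Otherwise an ideal point of a curve in it would give a nontrivial action of $G$ on a tree, in which $-1$ acts trivially, and hence an incompressible surface in $Y$ \cite{CS}. Call a point of $\mathcal X(G)$ \emph{non-cyclic} if it is the character of some representation whose image in $PSL_2(\C)$ is not cyclic. Add up the lengths of the local rings of $\mathcal X(G)$ at its non-cyclic points, and let $n(Y)$ be the maximum of this sum over all $G$.

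\begin{prop}\label{norm}
Let $\beta$ be a slope on $\partial M$ which is not a boundary slope, and suppose that $Y=M(\beta)$ is non-Haken. Then
\[
\|\beta\|\le s+4\,n(Y).
\]
If $\|\beta\|>s$, then $\rho(\beta)=\pm I$ for some $\rho\in R_0$.
\end{prop}

The characters of $Y$ may be reducible or non-reduced, and many branches of $\Gamma$ may pass through one of them. To treat all these cases together we deform the equation $\rho(\beta)=\pm I$.

\begin{proof}[{\bf Proof}]
Extend $\beta$ to a basis $\beta,\beta'$ of $H$. Suppose that $f_\beta$ and $f_{\beta'}$ both vanish at $z\in\Gamma$. At a point of $\widehat\Gamma$ over $z$, each function $\xi_\gamma^2-1$ lies in the ideal generated by $\xi_\beta^2-1$ and $\xi_{\beta'}^2-1$. Since $f_\gamma=(\xi_\gamma-\xi_\gamma^{-1})^2$, it follows that
\[
\min_{\gamma\ne0}Z_z(f_\gamma)=\min\{Z_z(f_\beta),Z_z(f_{\beta'})\}.
\]
This equality is trivial at the other points of $\Gamma$. Hence
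\[
\|\beta\|-s=\sum_{z\in\Gamma}\max\{0,\ Z_z(f_\beta)-Z_z(f_{\beta'})\}.
\]
By Theorem~\ref{cgls}~(3), ideal points contribute nothing to this sum. The function
\[
g=\frac{\xi_\beta-\xi_\beta^{-1}}{\xi_{\beta'}-\xi_{\beta'}^{-1}}
\]
is unchanged by $\xi\mapsto\xi^{-1}$. So it is a function on $\Gamma$, and $g^2=f_\beta/f_{\beta'}$. Therefore
\begin{equation}\label{eq:excess}
\|\beta\|-s=2\sum_{z\text{ not ideal}}Z_z(g).
\end{equation}
By Theorem~\ref{cgls}~(2), each non-ideal zero of $g$ lies over the character of some $\rho\in R_i$ with $\rho(\beta)=\pm I$ and non-cyclic image in $PSL_2(\C)$. Applying an automorphism of $\C$ which carries $R_i$ to $R_0$, we obtain the last assertion of the proposition.

It remains to bound the sum in \eqref{eq:excess}. In the product of the representation scheme of $\pi_1(M)$ with a line with coordinate $\varepsilon$, consider the closed subscheme defined by the matrix equation
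\begin{equation}\label{eq:deform}
\rho(\beta)-\rho(\beta)^{-1}=\varepsilon\bigl(\rho(\beta')-\rho(\beta')^{-1}\bigr).
\end{equation}
It is invariant under conjugation. Let $\mathcal W$ be its affine quotient. Taking $SL_2(\C)$-invariants is an exact functor, which has two consequences. First, $\mathcal W$ is a closed subscheme of the product of the character scheme of $M$ with the line. Second, its fibre $\mathcal W_0$ over $\varepsilon=0$ is the quotient of the scheme defined by $\rho(\beta)=\rho(\beta)^{-1}$.

For a matrix $B$ of determinant one, $B-B^{-1}=2B-(\tr B)I$. So the scheme $\rho(\beta)=\rho(\beta)^{-1}$ is the disjoint union of the schemes $\rho(\beta)=I$ and $\rho(\beta)=-I$. The first has quotient $\mathcal X(G)$ for the split extension $G$. For the second, let $G'$ be the quotient of $\pi_1(M)$ obtained by making $\beta$ central and imposing $\beta^2=1$. If $\beta$ is trivial in $G'$, the second scheme is empty. Otherwise $G'$ is a central extension of $\pi_1(Y)$ by $\{\pm1\}$, and the quotient is $\mathcal X(G')$. Thus $\mathcal W_0$ is finite, and its non-cyclic points have total length at most $2n(Y)$.

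Let $\chi$ be a point of $\mathcal W_0$ whose local ring has length $\ell_\chi$. By the Weierstrass finiteness theorem and Nakayama's lemma, the analytic local ring of $\mathcal W$ at $(\chi,0)$ is generated by $\ell_\chi$ elements as a $\C\{\varepsilon\}$-module. Hence for small $\varepsilon$ the fibre $\mathcal W_\varepsilon$ has at most $\ell_\chi$ points near $\chi$.

Now let $z$ be a zero of $g$ lying over $\chi$. For small $\varepsilon\ne0$, the equation $g=\varepsilon$ has $Z_z(g)$ distinct solutions near $z$. At each of them $f_{\beta'}\ne0$, so a corresponding representation is diagonalizable on $H$ and satisfies \eqref{eq:deform}. The map from $\Gamma$ to the character variety is injective away from a finite set. So these solutions, taken for all $z$ over $\chi$, give distinct points of $\mathcal W_\varepsilon$ near $\chi$. We conclude that
\[
\sum_{z\text{ over }\chi}Z_z(g)\le\ell_\chi .
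\]
Only non-cyclic points $\chi$ occur. Thus the sum in \eqref{eq:excess} is at most $2n(Y)$.
\end{proof}

\section{Proof of Theorem~\ref{main}--Part (II) and proof of Corollary~\ref{knots}}\label{sect:partII}

Let $(M,\alpha,\beta)$ be a triple as in Theorem~\ref{main}, and suppose that both fillings have $n\le N$. A non-Haken manifold has first Betti number zero, so $b_1(M)=1$. Since both fillings are non-Haken and $\Delta>1$, none of the alternatives in Theorem~\ref{cgls}~(4) can hold for $\alpha$ or $\beta$. So neither is a boundary slope, and Proposition~\ref{norm} applies to both.

\begin{lem}\label{small}
(1) $\|\alpha\|,\|\beta\|\le22N$.
\newline
(2) $\Area(P)\le 4N^2/(\sqrt\Delta-\sqrt2)^2$.
\newline
(3) There is $\rho\in R_0$ with $\rho(\alpha)=\pm I$ or $\rho(\beta)=\pm I$.
\end{lem}

\begin{proof}[{\bf Proof}]
Put $L=\max\{\|\alpha\|,\|\beta\|\}>0$ and $r=\sqrt{2/\Delta}$. Note that $r<1$; this is where we use $\Delta\ge3$. The parallelogram
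\[
\{a\alpha+b\beta:|a|+|b|\le r\}\subset H\otimes\R
\]
has area $2r^2\Delta=4$. By Minkowski's theorem it contains a nonzero $\delta\in H$. Then \eqref{eq:min} and the triangle inequality give
\[
s\le\|\delta\|\le rL<L .
\]
So one of $\|\alpha\|$, $\|\beta\|$ exceeds $s$, and (3) follows from Proposition~\ref{norm}. The same proposition gives $L\le s+4N\le rL+4N$. Hence
\[
L\le\frac{4N}{1-r}\le\frac{4N}{1-\sqrt{2/3}}\le22N,
\]
which is (1).

By \eqref{eq:width}, the polygon $P$ lies in a parallelogram on which $\alpha\cdot\nu$ and $\beta\cdot\nu$ each range over an interval of length $L/2$. This parallelogram has area
\[
\frac{L^2}{4\Delta}\le\frac{4N^2}{\Delta(1-r)^2}=\frac{4N^2}{(\sqrt\Delta-\sqrt2)^2}.\qedhere
\]
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{main}}]
Let $\rho\in R_0$ be given by Lemma~\ref{small}~(3), and let $\gamma\in\{\alpha,\beta\}$ satisfy $\rho(\gamma)=\pm I$. By Theorem~\ref{volume}, $\Vol(\rho)$ is the volume of a representation of $\pi_1(M(\gamma))$, and $|\Vol(\rho)|\le\vol(M(\gamma))$. Theorem~\ref{polygon}~(2) and Lemma~\ref{small}~(2) give
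\[
\vol(M)=|\Vol(\rho_0)|\le\vol(M(\gamma))+\frac{4\sqrt2\,\pi^2N^2}{(\sqrt\Delta-\sqrt2)^2}.
\]
Since $4\sqrt2\,\pi^2<56$, this proves part (2).

By Lemma~\ref{small} and \eqref{eq:width}, both $\Area(P)$ and $w(\gamma)$ are bounded by a number $c$ depending only on $N$. Both $\rho_0(\gamma)$ and $\rho(\gamma)$ have trace $\pm2$. So Lemma~\ref{finite} gives
\[
\Vol(\rho_0)\in\Vol(\rho)+D(c).
\]
In part (1) we take $N=\max\{n(Y_1),n(Y_2)\}$, and $\Vol(\rho)$ lies in a finite set determined by $Y_1$ and $Y_2$, by Theorem~\ref{volume}~(4). In part (3) we have $\Vol(\rho)=0$.

In either case $\vol(M)$ takes only finitely many values. By the J\o rgensen--Thurston theorem there are finitely many possibilities for $M$. For each of them, Lemma~\ref{small}~(1) leaves finitely many possibilities for $\alpha$ and $\beta$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{knots}}]
The number $|p|=|H_1(Y;\Z)|$ is fixed. For hyperbolic knots, apply Theorem~\ref{main}~(1) with $Y_1=S^3$ and $Y_2=Y$, where $\alpha$ is the meridian. The exterior together with the meridian determines the knot up to mirror image, so there are finitely many pairs.

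Let $K$ be the $(a,b)$-torus knot. As $p/q\ne ab$, the manifold $Y$ is Seifert fibred over $S^2$ with fibres of orders $|a|$, $|b|$ and $|qab-p|$ \cite{Mo}. If the last number is $1$, then $|qab|\le|p|+1$. Otherwise $Y$ has three singular fibres, and it determines their orders. In both cases there are finitely many choices for $(a,b,q)$.

Finally let $K$ be a satellite knot, with a nontrivial companion $J$. The companion torus compresses in $Y$. Since the slope is not an integer, the results of \cite{Ga1,Ga2,Sc} on surgery in solid tori show that $K$ is an $(a,b)$-cable of $J$, with winding number $b\ge2$. By \cite{Go} we then have
\[
p=qab\pm1,\qquad Y\cong S^3_J\bigl(p/(qb^2)\bigr).
\]
So $|qab|\le|p|+1$, which bounds $a$, $b$ and $q$. The pair $(J,p/(qb^2))$ again satisfies the conditions of the corollary, and its denominator is larger in absolute value. As the denominators of satellite pairs are bounded, repeating this step leads to a hyperbolic knot or a torus knot after a bounded number of steps. Thus every pair arises from one of the finitely many pairs already found by a bounded number of cablings with bounded parameters.
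\end{proof}

\end{document}
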